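# Bending of two-dimensional dark solitons by collisions in the nonlinear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Collisions of shallow two-dimensional dark solitons are analysed rigorously, for any number of solitons moving in distinct directions. Solitons of depth of order $\varepsilon^2$ pass through one another with a relative error of order $\varepsilon^4$. The leading error is computed explicitly. In a collision at angle $\alpha$, each soliton is bent backward by $(2+\cos\alpha)^2/[2(1-\cos\alpha)]$ times the longitudinal integral of the squared density deviation of the other. No change of positions, speeds or directions can absorb this bend. The order $\varepsilon^4$ is therefore sharp, and the collision is inelastic at every angle.

## I. Introduction

The defocusing nonlinear Schrödinger equation governs dark solitons in optical media and in repulsive Bose–Einstein condensates. On a planar background of unit density it reads
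$$i\phi_t=-\tfrac12\Delta\phi+(|\phi|^2-1)\phi. \tag{1}$$
The sound speed is 1. Where $\phi=\sqrt\rho\,e^{i\theta}\neq0$, with $\rho=1+n$, Eq. (1) is equivalent to $R_1=R_2=0$, where
$$R_1=\dot n+\operatorname{div}(\rho\nabla\theta),\qquad R_2=\dot\theta+\tfrac12|\nabla\theta|^2+n-Q(n),\qquad Q(n)=\frac{\Delta\sqrt\rho}{2\sqrt\rho}. \tag{2}$$

In one dimension the equation is integrable, and colliding dark solitons are merely shifted forward [1]. In two dimensions, Jones and Roberts [2] computed localized travelling waves. Béthuel, Gravejat and Saut [3] constructed such waves by minimizing the energy at fixed momentum. Here *soliton* means any such minimizer. Those of small momentum are shallow and contain no vortices.

Sakaguchi and Higashiuchi [4] saw two two-dimensional dark solitons survive a simulated head-on collision, and took this as evidence of soliton behaviour. Inelastic scattering by a vortex was later found numerically [5]. Rigorous long-wave theory gives the Kadomtsev–Petviashvili (KP-I) equation for waves moving in one direction [6] (see also [7]), and two decoupled waves in one dimension [8]. Inelasticity has been proved for some other nonintegrable equations, for example in [9,10]. We know of no corresponding theorem for two-dimensional dark solitons.

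In this paper we first prove uniform decay bounds for shallow solitons. We then compute the effect of a collision at any angle and prove that the solitons survive it. Finally we show that the collision is inelastic.

All limits are taken along a sequence $\varepsilon\to0$, and we pass to subsequences so that bounded parameters converge. We write $\|\cdot\|$ for the $L^2(\mathbb R^2)$ norm and $\Box=\partial_t^2-\Delta$.

## II. Shape of a shallow two-dimensional dark soliton

Fix $K>1$. Consider a soliton with momentum in $[\varepsilon/K,K\varepsilon]$ and velocity $v=ce$, $|e|=1$. Let its centre, a minimum of the density, be $a+vt$. With $\perp$ denoting rotation by $\pi/2$, put
$$X=\varepsilon e\cdot(x-a-vt),\qquad Y=\varepsilon^2e^\perp\cdot(x-a),\qquad r=(1+X^2+Y^2)^{1/2},$$
$$\theta=\varepsilon\Theta(X,Y),\qquad n=\varepsilon^2N(X,Y),\qquad \sigma^2=(1-c^2)/\varepsilon^2.$$
We use three known facts, stated in our units.

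**(F1)** For small $\varepsilon$ the soliton has no zero and $\sigma\asymp1$. The functions $N,\Theta_X,\varepsilon\Theta_Y$ are uniformly bounded in every $W^{k,q}$, $1<q\le\infty$ [11].

**(F2)** Along subsequences, $N$ and $\Theta_X$ converge in these spaces to the same KP-I ground state [11,12]. The ground state is the lump [13]. Thus the limit is $\Theta^0_X$, where
$$\Theta^0=\frac{-2X}{X^2+\sigma^2Y^2+3/(4\sigma^2)},\qquad \sigma^2\Theta^0_{XX}+\Theta^0_{YY}+\Big(\tfrac32(\Theta^0_X)^2-\tfrac14\Theta^0_{XXX}\Big)_X=0. \tag{3}$$

**(F3)** For each fixed soliton, $n$ and $\nabla\phi$ are $O(|x|^{-2})$ [14].

We normalize $\theta$ to vanish at infinity. We need decay that is uniform in $\varepsilon$.

**Lemma 1.** For every multi-index $\beta$,
$$|\partial^\beta\Theta|\le C_\beta r^{-\min(1+|\beta|,3)},\qquad |\partial^\beta N|\le C_\beta r^{-\min(2+|\beta|,3)}.$$

*Proof.* Rescaling $\varepsilon$, we may take $\sigma=1$. The soliton satisfies
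$$\Delta\theta-v\cdot\nabla n=-\operatorname{div}(n\nabla\theta),$$
$$(1-\tfrac14\Delta)n-v\cdot\nabla\theta=-\frac{|\nabla\theta|^2}{2}+\frac{|\nabla n|^2}{8\rho^2}-\operatorname{div}\frac{n\nabla n}{4\rho}.$$
Let $V=(N,N_X,\varepsilon N_Y,\Theta_X,\varepsilon\Theta_Y)$. For the Fourier variable $\xi$ dual to $(X,Y)$, set $\eta=(\xi_1,\varepsilon\xi_2)$ and $P=|\xi|^2+\frac14|\eta|^4$.

Inverting the left-hand sides expresses each component of $\hat V$ as a finite sum of terms $\eta^\gamma P^{-1}\hat G$ with $2\le|\gamma|\le4$. For $\hat\Theta$ the same holds with $1\le|\gamma|\le3$. Each $G$ is a smooth function of $V$ that vanishes to second order at $V=0$, uniformly in $\varepsilon$.

For $2\le|\gamma|\le4$, the multiplier $m=\eta^\gamma/P$ satisfies $|m|\lesssim1$ and $|\nabla m|\lesssim1+|\xi|^{-1}$. Hence
$$\int\frac{|m(\xi)-m(\xi')|^2}{|\xi-\xi'|^3}\,d\xi'\lesssim1+|\xi|^{-1}.$$
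By Hardy's inequality, multiplication by $m$ is bounded on $H^{1/2}(\mathbb R^2)$. Therefore $\|r^{1/2}V\|\le C\|r^{1/2}|V|^2\|$, and both sides are finite by (F3).

By (F2), the first four components of $V$ are uniformly small outside a large disc. The fifth tends to zero uniformly, since it is bounded in every $H^k$ and its $X$ derivative tends to zero in those spaces. Absorbing the exterior contribution gives $\|r^{1/2}V\|\le C$. Interpolation with (F1) on unit discs shows that $V$ and all its derivatives are $O(r^{-1/3})$.

Now split $\xi^\gamma/P$, $|\gamma|\ge1$, by a smooth cutoff at $|\xi|\sim1$. The low-frequency part is a symbol of order $|\gamma|-2$, so dyadic decomposition bounds its kernel by $Cr^{-|\gamma|}$. The high-frequency part, divided by a large power of $1+|\xi|^2$, has a kernel $O(r^{-4})$.

Suppose that $V$ and all its derivatives are $O(r^{-p})$. Then $G$ and all its derivatives are $O(r^{-2p})$. Convolution improves $p$ to any number below $2p$ if $p\le1$, and to 2 if $p>1$. After three steps $G$ and its derivatives are $O(r^{-4})$. One more convolution proves the lemma. ∎

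Let $S(m,p)$ be the class of functions of $(X,Y)$ that are $O(\varepsilon^mr^{-p})$ together with each of their $(X,Y)$ derivatives. The operators $\partial_t=-ce\cdot\nabla$, $\partial_\perp=e^\perp\cdot\nabla$ and $\Box=(1-c^{-2})\partial_t^2-\partial_\perp^2$ raise $m$ by 1, 2 and 4, respectively. We have
$$\theta\in S(1,1),\quad \dot\theta\in S(2,2),\quad n+\dot\theta\in S(4,2),\quad Q(n)+\tfrac14\partial_t^3\theta\in S(6,2).$$

The field $\rho\nabla\theta-nv$ is divergence free. Hence there is a stream function $\psi(X,Y)$ with $\dot\psi=\rho\theta_\perp$ and $\psi_\perp=-\rho\dot\theta/c^2-n$. Using $R_2=0$ we obtain
$$\dot\psi=\theta_\perp+S(5,2),\qquad \psi_\perp=(1-c^{-2})\dot\theta+\tfrac32\dot\theta^2+\tfrac14\partial_t^3\theta+S(6,2). \tag{4}$$
Thus $\psi_X,\psi_Y\in S(2,2)$. Integration along rays and circles gives $\psi\in S(2,1)$ for a suitable additive constant. Eliminating $\psi$ from (4) gives
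$$\Box\theta+\partial_t\big(\tfrac32\dot\theta^2+\tfrac14\partial_t^3\theta\big)\in S(7,2). \tag{5}$$

## III. Collision of two-dimensional dark solitons at arbitrary angles

Take $J\ge2$ solitons $\phi_j(t,x)$ with momenta in $[\varepsilon/K,K\varepsilon]$, and attach the index $j$ to the notation above. We assume
$$|e_j-e_k|\ge1/K\quad(j\ne k),\qquad |a_j|\le K\varepsilon^{-2}. \tag{6}$$
The solitons have transverse length of order $\varepsilon^{-2}$, so they meet at times $|t|\lesssim\varepsilon^{-2}$. For each pair define
$$\mu_{jk}=e_j\cdot e_k=\cos\alpha_{jk},\qquad \kappa_{jk}=-\frac{1+2\mu_{jk}}{2(1-\mu_{jk})},\qquad y_{jk}=\frac{(e_k-e_j)^\perp\cdot(a_j-a_k)}{1-\mu_{jk}}.$$
The number $y_{jk}$ is the impact parameter.

Far from the collision, soliton $j$ is displaced rigidly by the tails of the others, through the distance
$$s_j(t)=\sum_{k\ne j}\kappa_{jk}\,\theta_k(t,a_j+v_jt)=O(1/|t|).$$
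The collision itself will produce the backward displacement
$$D_j(y)=\sum_{k\ne j}\frac{(2+\cos\alpha_{jk})^2}{2(1-\cos\alpha_{jk})}\;\pi\left[(1-c_k^2)(y-y_{jk})^2+\frac{3}{4(1-c_k^2)}\right]^{-3/2}. \tag{7}$$
With $y_j=e_j^\perp\cdot(x-a_j)$, set
$$\Phi_{\rm free}=\prod_j\phi_j(t,x-s_je_j),\qquad \Phi_{\rm bent}=\prod_j\phi_j\big(t,x-s_je_j+D_j(y_j)e_j\big).$$

We measure errors by the energy distance
$$d(\phi,\Phi)=\|\nabla(\phi/\Phi)\|+\big\||\phi|^2-|\Phi|^2\big\|.$$
Since $d(\phi_j,1)\asymp\varepsilon^{1/2}$, a distance $\varepsilon^{9/2}$ is a relative error $\varepsilon^4$. Let $\mathcal M$ be the set of all products of $J$ solitons with momenta at most $K\varepsilon$ and arbitrary centres and directions.

**Theorem.** Let $\varepsilon^{-8/3}\ll T_\pm\le K\varepsilon^{-3}$. Let $\phi$ be a finite-energy solution of (1) with
$$d\big(\phi(-T_-),\Phi_{\rm free}(-T_-)\big)=o(\varepsilon^{9/2}).$$

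(a) If $T_+\ll\varepsilon^{-3}$, then $d\big(\phi(T_+),\Phi_{\rm bent}(T_+)\big)=o(\varepsilon^{9/2})$.

(b) In the whole stated range of $T_+$,
$$\inf_{\Phi\in\mathcal M}d\big(\phi(T_+),\Phi\big)\asymp\varepsilon^{9/2}.$$

The angular factor in (7) equals 2 at a right angle and takes its minimum $1/4$ in a head-on collision. A central head-on collision with a soliton of speed $c$ sets the centre back by $\frac{2\pi}{3\sqrt3}(1-c^2)^{3/2}$. The larger forward shift of one-dimensional solitons comes from their phase jump, which a two-dimensional soliton lacks.

The proof begins with the overlap of the solitons. Write $\|\cdot\|_*=\varepsilon^{3/2}\|\cdot\|$. This is the $L^2$ norm in any of the coordinate systems $(X_j,Y_j)$.

**Lemma 2.** Let $j,k,l$ be distinct.

(i) $\iint r_j^{-2}r_k^{-2}\,dx\,dt\lesssim\varepsilon^{-4}$. The part with $|t|\ge T$ is $o(\varepsilon^{-4})$ if $T\gg\varepsilon^{-2}$.

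(ii) $\int_{|t|\le K\varepsilon^{-3}}\|r_j^{-1}r_k^{-1}r_l^{-1}\|\,dt\lesssim\varepsilon^{-2}|\log\varepsilon|$.

(iii) For $|t|\gg\varepsilon^{-8/3}$,
$$\|r_j^{-1}r_k^{-1}\|_*=o(1),\qquad \|r_j^{-2}r_k^{-1}\|_*=o(\varepsilon),\qquad \|r_j^{-2}r_k^{-2}\|_*=o(\varepsilon^2),$$
$$\big\|r_j^{-3}\,[\theta_k-\theta_k(t,a_j+v_jt)]\big\|_*=o(\varepsilon^3).$$

*Proof.* Put $Z=\varepsilon^2(v_j-v_k)^\perp\cdot(x-v_jt)$. This is unchanged if $v_jt$ is replaced by $v_kt$. By (6),
$$r_j\asymp1+|X_j|+|Z|,\qquad r_k\asymp1+|X_k|+|Z|.$$
Moreover $dx\,dt\asymp\varepsilon^{-4}dX_j\,dX_k\,dZ$, and
$$|t|\lesssim\varepsilon^{-1}(|X_j|+|X_k|)+\varepsilon^{-2}(1+|Z|). \tag{8}$$
The function $r_j^{-2}r_k^{-2}$ is integrable in $(X_j,X_k,Z)$, which proves (i).

For (ii), choose $\lambda_je_j+\lambda_ke_k+\lambda_le_l=0$ with $\max|\lambda_i|=1$. Three distinct points of a circle are not collinear, so $|\sum\lambda_ic_i|\asymp1$. Hence $|\sum\lambda_iX_i|\asymp\varepsilon|t-t_0|$ for some $t_0$. At each point one term, say $|\lambda_lX_l|$, is therefore $\gtrsim\varepsilon|t-t_0|$.

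Since $|e_j\wedge e_k|\asymp|\lambda_l|$, integration in $(X_j,X_k)$ bounds the norm over this set by $C\varepsilon^{-1}|\lambda_l|^{1/2}/(\varepsilon|t-t_0|)$. Using the most transverse pair, the full norm is also $O(\varepsilon^{-1})$. Integration in time proves (ii).

For (iii), put $L=\varepsilon|t|\gg\varepsilon^{-5/3}$ and $R=\varepsilon^2|t|\gg\varepsilon^{-2/3}$. By (8), every point has $r_j\gtrsim L$, or $r_k\gtrsim L$, or $|Z|\gtrsim R$. On the last set, $\|r_j^{-p}r_k^{-q}\|_*\lesssim R^{1-p-q}$ for $p,q\ge1$. The first three norms are thus bounded by multiples of
$$R^{-1/2},\qquad L^{-1}+R^{-2},\qquad L^{-2}+R^{-3},$$
where the first uses Hölder's inequality in $L^4$.

For the fourth norm, take a disc about $a_j+v_jt$ whose radius is a small multiple of $|t|$. Inside it $r_k\gtrsim L$, so the bracket is $O(L^{-2}r_j)$. Outside it $r_j\gtrsim R$, and the bracket is $O(\varepsilon r_k^{-1}+\varepsilon L^{-1})$. The norm is at most a multiple of
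$$L^{-2}+\varepsilon(L^{-1}R^{-2}+R^{-3})=o(\varepsilon^3).\qquad∎$$

## IV. Interaction of the solitons and creation of the bend

For solitary water waves, Miles [15] found the first correction in an oblique interaction. Su and Mirie [16] found a distortion at higher order in a head-on collision. The term $B^0$ below is the analogue of Miles's correction. It leaves no permanent shift here, so the expansion must be continued.

For a pair $j,k$, write $f=\theta_j$ and $g=\theta_k$, and drop the indices on $\mu,\kappa$. In computations for this pair we reverse $e_k^\perp$, and with it the sign of $\psi_k$. Then $e_j\cdot e_k^\perp=e_k\cdot e_j^\perp=:\nu$, with $\nu^2=1-\mu^2$. Define
$$B^0=\kappa\,\partial_t(fg),\qquad B^1=\frac{3\nu}{2(1-\mu)^2}\,\partial_t(f\psi_k+g\psi_j),\qquad B^3=\delta_{jk}\dot f+\delta_{kj}\dot g,$$
$$\delta_{jk}(t,x)=-\tfrac12(2+\mu)^2\int_{-\infty}^0\dot g^2(t+s,x+v_js)\,ds. \tag{9}$$
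A further term $B^2$ will be a finite sum of products $ab$ with
$$a\in S_j(m,1),\qquad b\in S_k(5-m,1). \tag{10}$$
The terms $B^0,B^1,B^2,B^3$ have orders $\varepsilon^3,\varepsilon^4,\varepsilon^5,\varepsilon^5$. Let $B$ be their sum, and set
$$\theta=\sum_j\theta_j+\sum_{j<k}B,\qquad n=-\dot\theta-\tfrac12|\nabla\theta|^2+Q_*,$$
$$Q_*=\sum_jQ(n_j)-\tfrac14\sum_{j<k}\Big[\Delta(\dot B^0+\nabla f\cdot\nabla g)+n_j\Delta n_k+n_k\Delta n_j+\nabla n_j\cdot\nabla n_k\Big].$$
The approximate solution is $\Psi=\sqrt{1+n}\,e^{i\theta}$. Let $\Psi_0$ be defined in the same way with $B^3$ omitted.

**Lemma 3.** One can choose $B^2$ so that the residuals (2) of $\Psi$ satisfy
$$|R_1|+|\nabla R_1|+|\nabla R_2|\lesssim\varepsilon^9\sum r_j^{-2}+\varepsilon^8\sum r_j^{-1}r_k^{-1}+\varepsilon^7\sum r_j^{-1}r_k^{-1}r_l^{-1}, \tag{11}$$
with sums over distinct indices. For $\Psi_0$, the first term on the right is replaced by $\varepsilon^7\sum r_j^{-2}r_k^{-2}$.

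*Proof.* Call a term *negligible* if it and its gradient obey the bound in (11). Every derivative gains at least one power of $\varepsilon$.

We have $Q(n)=\frac14\Delta n-\frac14n\Delta n-\frac18|\nabla n|^2$ up to cubic terms, and
$$n=\sum n_j-\sum_{j<k}(\dot B^0+\nabla f\cdot\nabla g)+O\Big(\varepsilon^5\sum r_j^{-1}r_k^{-1}+\varepsilon^6\sum r_j^{-2}\Big).$$
Hence the gradient of $R_2=Q_*-Q(n)$ is negligible.

For the other residual, put $A(a,b)=2\partial_t(\nabla a\cdot\nabla b)+\dot a\Delta b+\dot b\Delta a$. Then
$$-R_1=\Box\theta+\tfrac12A(\theta,\theta)+\tfrac12\operatorname{div}(|\nabla\theta|^2\nabla\theta)-\dot Q_*-\operatorname{div}(Q_*\nabla\theta).$$
The terms involving only one soliton cancel exactly. Those involving three or more are negligible. In a term of order $\varepsilon^7$, a gradient acting on a function of soliton $j$ may be replaced by $-e_j\partial_t$.

Call $\dot a\dot b$ *removable* if $a,b$ satisfy (10). We write $\equiv$ for equality modulo negligible terms and finite sums of removable ones. The contribution of one pair to $-R_1$ is
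$$\equiv\Box B+A(f,g)+A(f+g,B^0)+C_3+\tfrac\kappa4\big(g\,\partial_t^5f+f\,\partial_t^5g\big). \tag{12}$$
Here $C_3$ is the mixed part of $\frac12\operatorname{div}(|\nabla(f+g)|^2\nabla(f+g))$. The last term comes from $-\dot Q_*$. All other terms of order $\varepsilon^7$ arising from $Q_*$ are bilinear with both $f$ and $g$ differentiated, so they are removable.

For functions $a,b$ of solitons $j,k$, we have $\Box(ab)=b\Box a+a\Box b+2\Gamma(a,b)$, where
$$\Gamma(a,b)=\dot a\dot b-\nabla a\cdot\nabla b=\Big(1-\frac{\mu}{c_jc_k}\Big)\dot a\dot b+\nu\Big(\frac{\dot ab_\perp}{c_j}+\frac{a_\perp\dot b}{c_k}\Big)+\mu a_\perp b_\perp. \tag{13}$$
We evaluate (12) in four parts. Below, "sym" denotes all the preceding terms on the same side with $j$ and $k$ exchanged.

First, the choice of $\kappa$ gives the exact identity
$$\Box B^0+A(f,g)=3\partial_t\Big(\dot f\dot g-\frac{\Gamma(f,g)}{1-\mu}\Big)+\kappa\partial_t(g\Box f+f\Box g)-\dot g\Box f-\dot f\Box g.$$
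By (5), $\dot g\Box f\equiv0$. By (4), $\partial_t(f_\perp g_\perp)\equiv\partial_t(\dot\psi_j\dot\psi_k)\equiv0$. Also $\varepsilon^2\partial_t(\dot f\dot g)\equiv0$. Therefore
$$\Box B^0+A(f,g)\equiv-\frac{3\nu}{1-\mu}\partial_t(\dot fg_\perp)+\kappa g\,\partial_t\Box f+\text{sym}. \tag{14}$$

Second, (4) gives $\partial_t(\dot f\,\partial_\perp\psi_k)\equiv\frac32\ddot f\dot g^2$ and $\partial_t(f_\perp\dot\psi_k)\equiv0$. Hence (13) yields
$$\Box B^1\equiv\frac{3\nu}{1-\mu}\partial_t(\dot fg_\perp)+\frac{9(1+\mu)}{2(1-\mu)}\ddot f\dot g^2+\text{sym}. \tag{15}$$

Third, replacing gradients by time derivatives gives, at leading order,
$$A(g,ab)=(1+2\mu)\big[\ddot a\,\dot gb+\dot a\,\partial_t(\dot gb)+\dot a\,\dot g\dot b\big]+3a\,\partial_t(\dot g\dot b).$$
Apply this to $(a,b)=(\dot f,g)$ and $(f,\dot g)$, using $g\dot g=\partial_t(g^2/2)$. The result is
$$A(f+g,B^0)\equiv2\kappa(1+2\mu)\ddot f\dot g^2+3\kappa g\,\partial_t(\dot f\ddot f)+\text{sym}. \tag{16}$$

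Fourth,
$$C_3\equiv-\operatorname{div}\big[(\mu e_k+\tfrac12e_j)\dot f\dot g^2\big]+\text{sym}\equiv(\mu^2+\tfrac12)\ddot f\dot g^2+\text{sym}. \tag{17}$$

Insert (14)–(17) in (12). The terms containing $\dot fg_\perp$ cancel. Those with $g$ undifferentiated add up to
$$\kappa g\,\partial_t\big(\Box f+3\dot f\ddot f+\tfrac14\partial_t^4f\big),$$
which is negligible by (5). The coefficient of $\ddot f\dot g^2$ is
$$\frac{9(1+\mu)}{2(1-\mu)}-\frac{(1+2\mu)^2}{1-\mu}+\mu^2+\frac12=(2+\mu)^2. \tag{18}$$

It remains to cancel the removable terms and $(2+\mu)^2(\ddot f\dot g^2+\ddot g\dot f^2)$. Under (10), Eq. (13) gives $\Box(ab)=2(1-\mu)\dot a\dot b$ up to a negligible term. For each removable term $\dot a\dot b$ we therefore put $-ab/[2(1-\mu)]$ into $B^2$.

Finally, (9) shows that
$$\delta_{jk}\in S_k(3,0),\qquad (\partial_t+v_j\cdot\nabla)\delta_{jk}=(v_j-v_k)\cdot\nabla\delta_{jk}=-\tfrac12(2+\mu)^2\dot g^2.$$
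The vectors $v_j-v_k$ and $e_k^\perp$ are uniformly independent. Hence the first derivatives of $\delta_{jk}$ lie in $S_k(4,4)+S_k(5,0)$. Up to negligible terms, it follows that
$$\Box(\delta_{jk}\dot f)=2\ddot f\,(\partial_t+v_j\cdot\nabla)\delta_{jk}=-(2+\mu)^2\ddot f\dot g^2.$$
This proves (11).

The first sum in (11) is needed only for terms containing $B^3$, since all other terms decay in the variables of two solitons. Omitting $B^3$ leaves $\ddot f\dot g^2=O(\varepsilon^7r_j^{-2}r_k^{-2})$ and its symmetric term uncancelled. This proves the claim for $\Psi_0$. ∎

**Lemma 4.** If $T\gg\varepsilon^{-8/3}$, the following distances are all $o(\varepsilon^{9/2})$:
$$d(\Psi_0,\Phi_{\rm free})\ \text{at }t=\pm T,\qquad d(\Psi,\Phi_{\rm free})\ \text{at }t=-T,\qquad d(\Psi,\Phi_{\rm bent})\ \text{at }t=T.$$

*Proof.* We compare $\nabla\theta$ and $n$ up to $o(\varepsilon^6)$ in $\|\cdot\|_*$. The same estimates apply to $\nabla n$. For a first derivative $\partial$ in space or time,
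$$\begin{aligned}
\partial B^0&=\kappa(g\,\partial\dot f+f\,\partial\dot g)+O(\varepsilon^4r_j^{-2}r_k^{-2}),\\
\partial B^1&=O\big(\varepsilon^5(r_j^{-2}r_k^{-1}+r_j^{-1}r_k^{-2})\big),\\
\partial B^2&=O(\varepsilon^6r_j^{-1}r_k^{-1}),\\
\partial(\delta_{jk}\dot f)&=\delta_{jk}\,\partial\dot f+O(\varepsilon^6r_j^{-2}r_k^{-2}+\varepsilon^7r_j^{-2}).
\end{aligned}$$
By Lemma 2(iii), all the $O$ terms may be dropped. The other mixed terms in $n$, and those in $\prod(1+n_j)$, have the same forms.

Since $|\partial\dot f|\lesssim\varepsilon^3r_j^{-3}$, Lemma 2(iii) also allows us to replace $g$ in $g\,\partial\dot f$ by its value at the centre of soliton $j$. To the required accuracy,
$$(\nabla\theta,n)=\sum_j\Big[1+\Big(s_j+\sum_{k\ne j}\delta_{jk}\Big)\partial_t\Big](\nabla\theta_j,n_j). \tag{19}$$

Now fix $(X_j,Y_j)$, and return to the original orientation of $e_k^\perp$. Along the path in (9), $X_k$ decreases at the rate $\varepsilon(1-\mu+o(1))$ and vanishes at a time $O(\varepsilon^{-2})$. The coordinate $Z$ is constant on this path, so $Y_k=\varepsilon^2y_{jk}-Y_j+o(1)$ while $X_k$ is bounded. From (3),
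$$\int(\Theta^0_X)^2\,dX=\pi\big[\sigma^2Y^2+3/(4\sigma^2)\big]^{-3/2}.$$
By (F2) and Lemma 1, $\sum_k\delta_{jk}$ is therefore $o(\varepsilon^3)$ at $t=-T$ and $-D_j(y_j)+o(\varepsilon^3)$ at $t=T$. Dominated convergence lets us insert these values in (19).

The result is the first-order Taylor expansion of the displaced solitons. The displacements are $o(\varepsilon^2)$ and $D_j'=O(\varepsilon^5)$, so the remainders are $o(\varepsilon^6)$. For $\Psi_0$, omit $\delta_{jk}$ throughout. ∎

## V. Stability against the collision

We compare the true and approximate solutions by a modulated energy, as in the semiclassical analysis of Lin and Zhang [17]. The true solution is allowed to have zeros. Equation (1) is globally well posed in the energy space, with a continuous flow that preserves the condition $\Delta\phi\in L^2$ [18].

For any $w$ and any bounded $F\in L^2$,
$$\big|\,\|wF\|-\|F\|\,\big|\le\|F\|_\infty\,\big\||w|^2-1\big\|. \tag{20}$$
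Our reference states have modulus near 1 and bounded gradient. For two of them, $\Phi$ and $\Phi'$, take $w=\phi/\Phi$ and $F=\nabla\log(\Phi/\Phi')$ in (20). It follows that each of $d(\phi,\Phi)$, $d(\phi,\Phi')$, $d(\Phi',\Phi)$ is at most a constant times the sum of the other two.

**Lemma 5.** If $|t_1|,|t_2|\le K\varepsilon^{-3}$, then
$$d(\phi,\Psi)(t_2)\lesssim d(\phi,\Psi)(t_1)+\Big|\int_{t_1}^{t_2}\big(\|R_1\|_{H^1}+\|\nabla R_2\|\big)\,dt\Big|.$$
The same holds for $\Psi_0$.

*Proof.* Put $w=\phi/\Psi$, $m=|w|^2-1$ and $\mathcal R=-R_2+iR_1/(2\rho)$. Then
$$w_t=-\nabla\theta\cdot\nabla w+i\Big[\frac{\operatorname{div}(\rho\nabla w)}{2\rho}-\rho mw\Big]+i\mathcal Rw.$$
The quantity $H=\frac12\int(\rho|\nabla w|^2+\rho^2m^2)$ is comparable to $d(\phi,\Psi)^2$. The bracket is a real multiple of the variational derivative of $H$, so it does not contribute to $\dot H$. Integration by parts gives
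$$\dot H=-\int\rho\sum_{p,q}\theta_{x_px_q}\operatorname{Re}(w_{x_p}\bar w_{x_q})-\frac12\int\rho^2m^2\Delta\theta-\int\rho R_1m+\operatorname{Re}\int i\rho w\nabla\mathcal R\cdot\nabla\bar w.$$
Both $\nabla^2\theta$ and $\nabla\mathcal R$ are uniformly $O(\varepsilon^3)$. By (20),
$$|\dot H|\lesssim\varepsilon^3H+\big(\|R_1\|_{H^1}+\|\nabla R_2\|\big)\sqrt H.$$
Gronwall's inequality proves the claim when $\Delta\phi\in L^2$. Density and continuity of the flow give the general case. ∎

We now integrate (11), using Lemma 2 and the Cauchy–Schwarz inequality in time for the middle sum. For $\Psi$ and $T\le K\varepsilon^{-3}$,
$$\int_{-T}^T\big(\|R_1\|_{H^1}+\|\nabla R_2\|\big)\,dt\lesssim\varepsilon^{9/2}\big[\varepsilon^3T+(\varepsilon^3T)^{1/2}\big]+\varepsilon^5|\log\varepsilon|. \tag{21}$$
For $\Psi_0$, the integral over $T_0\le|t|\le K\varepsilon^{-3}$ is $o(\varepsilon^{9/2})$ whenever $T_0\gg\varepsilon^{-8/3}$. This uses the tail bound in Lemma 2(i), together with (ii) and the third bound in (iii). Lemmas 4 and 5 then give the following property.

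**(P)** Let $t_1,t_2$ have the same sign, with $\varepsilon^{-8/3}\ll|t_i|\le K\varepsilon^{-3}$. If $d(\phi,\Phi_{\rm free})=o(\varepsilon^{9/2})$ at $t_1$, the same holds at $t_2$.

By (P), we may replace $T_-$ by $\min(T_-,\varepsilon^{-11/4})$. Lemmas 4 and 5 with (21) show that $d(\phi,\Phi_{\rm bent})$ at time $T_+$ is $o(\varepsilon^{9/2})$ if $T_+\ll\varepsilon^{-3}$. This proves (a).

For general $T_+$, the same distance is $O(\varepsilon^{9/2})$. Since $d(\Phi_{\rm bent},\Phi_{\rm free})=O(\varepsilon^{9/2})$ and $\Phi_{\rm free}(T_+)\in\mathcal M$, the upper bound in (b) follows.

## VI. Inelasticity of the collision

Suppose that the lower bound in (b) fails. Then, along a subsequence, $d(\phi(T_+),\tilde\Phi)=o(\varepsilon^{9/2})$ for some $\tilde\Phi\in\mathcal M$.

We first identify the factors of $\tilde\Phi$. In the coordinates $(X_j,Y_j)$, both $\varepsilon^{-2}(|\tilde\Phi|^2-1)$ and $\varepsilon^{-2}e_j\cdot\nabla\arg\tilde\Phi$ converge to $\Theta^0_X$ in $L^2_{\rm loc}$. By Lemma 1, a factor contributes zero to these limits in each of three cases:

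- its momentum is $o(\varepsilon)$;
- its axis makes an angle $\gg\varepsilon$ with the axis of soliton $j$;
- neither of these holds, but its centre leaves every bounded set in $(X_j,Y_j)$.

For each $j$, some factor avoids all three cases. These factors are distinct, because the original centres are at distances $\gg\varepsilon^{-2}$. They therefore exhaust the $J$ factors. Equality of the two limits excludes motion in the direction $-e_j$. Thus the $j$th factor has velocity $v_j+O(\varepsilon)$ and centre $a_j+v_jT_++O(\varepsilon^{-2})$.

It follows that $\tilde\Phi=\tilde\Phi_{\rm free}(T_+)$ for a second configuration satisfying the assumptions of Section III, with a larger $K$. Its points $\tilde a_j$ are found by contraction, since the drifts $\tilde s_j$ depend on them with Lipschitz constant $O(T_+^{-2})$.

Put $T=\min(T_+,\varepsilon^{-11/4})$. Apply (P) to the second configuration and (a) to the first. We obtain
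$$d\big(\tilde\Phi_{\rm free}(T),\Phi_{\rm bent}(T)\big)=o(\varepsilon^{9/2}). \tag{22}$$
The identification of factors applies again at time $T$.

We now work on bounded sets in the scaled coordinates of soliton 1, centred at $a_1+v_1T+s_1e_1$. Let $(\Theta,N)$ describe the unbent soliton and $(\tilde\Theta,\tilde N)$ the matching factor. Both pairs are bounded with all derivatives. Put $b(Y)=\varepsilon^{-3}D_1(Y/\varepsilon^2)$. By (7), $b$ converges to a smooth positive function that vanishes at infinity and has bounded derivative.

On these sets all other solitons have $r_k\gtrsim L=\varepsilon T\gg\varepsilon^{-5/3}$. By Lemma 1, their contributions to the scaled density and to the $X$ derivative of the scaled phase are constants $O(L^{-2})$, up to errors $O(L^{-3}/\varepsilon)=o(\varepsilon^4)$. Their contribution to the $Y$ derivative of the phase is $O(L^{-2}/\varepsilon)=o(\varepsilon^2)$. Thus (22) gives, in $L^2_{\rm loc}$,
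$$\begin{aligned}
u:=\tilde\Theta_X-\Theta_X&=\varepsilon^4b\,\Theta_{XX}+\lambda+o(\varepsilon^4),\\
z:=\tilde N-N&=\varepsilon^4b\,N_X+\lambda'+o(\varepsilon^4),\\
\tilde\Theta_Y-\Theta_Y&=o(\varepsilon^2),
\end{aligned} \tag{23}$$
with constants $\lambda,\lambda'=o(\varepsilon^2)$.

Consider a travelling wave with velocity $ce_1+\varepsilon\beta e_1^\perp$, and put $\sigma^2=(1-c^2)/\varepsilon^2$. Equations (2) imply $N=\Theta_X+O(\varepsilon^2)$ and
$$\sigma^2\Theta_{XX}-2\beta\Theta_{XY}+\Theta_{YY}+\big(N\Theta_X+\tfrac12\Theta_X^2-\tfrac14N_{XX}\big)_X=\varepsilon^2G. \tag{24}$$
Here $G$ is a smooth function of $\varepsilon^2,\sigma^2,\beta$ and finitely many derivatives of $N$ and $\nabla\Theta$. Our two waves have the bounded parameters $(\sigma^2,0)$ and $(\tilde\sigma^2,\beta)$.

Subtract their equations and differentiate in $X$. In the sense of distributions,
$$\begin{aligned}
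&(\tilde\sigma^2-\sigma^2)\tilde\Theta_{XXX}-2\beta\tilde\Theta_{XXY}+\sigma^2u_{XX}+u_{YY}\\
&\quad+\big[\tilde Nu+\Theta_Xz+\tfrac12(\tilde\Theta_X+\Theta_X)u-\tfrac14z_{XX}\big]_{XX}
=o(\varepsilon^4)+O(\varepsilon^2)\big(|\tilde\sigma^2-\sigma^2|+|\beta|\big).
\end{aligned}$$
Insert (23). The constants contribute $(2\lambda+\lambda')\tilde\Theta_{XXX}+o(\varepsilon^4)$. The terms containing $b$ contribute $\varepsilon^4\mathcal L(bF)+o(\varepsilon^4)$, where
$$F=\Theta^0_{XX},\qquad \mathcal LU=\sigma^2U_{XX}+U_{YY}+\big(3\Theta^0_XU-\tfrac14U_{XX}\big)_{XX}.$$
Differentiating (3) twice gives $\mathcal LF=0$, so $\mathcal L(bF)=b''F+2b'F_Y$. With $\lambda_*=\tilde\sigma^2-\sigma^2+2\lambda+\lambda'$, we conclude that
$$\lambda_*F_X-2\beta F_Y+\varepsilon^4(b''F+2b'F_Y)=o\big(\varepsilon^4+|\lambda_*|+|\beta|\big).$$

Divide by $\varepsilon^4+|\lambda_*|+|\beta|$ and pass to the limit. This gives constants, not all zero, such that
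$$k_1F_X+k_2F_Y+k_3(b''F+2b'F_Y)=0.$$
The function $F$ is odd in $X$, so $k_1=0$. Since $F_Y\not\equiv0$, we must have $k_3\ne0$. Multiplication by $2F$ gives
$$\partial_Y\big[(k_2+2k_3b')F^2\big]=0.$$
The bracket tends to zero as $Y\to\infty$, so it vanishes identically. Hence $b'$ is constant. This is impossible for a positive function that vanishes at infinity, and the theorem is proved. ∎

## VII. Summary

We have proved that shallow two-dimensional dark solitons survive collisions at every angle, with a relative defect of exact order $\varepsilon^4$. The defect is the backward bend (7), and it adds over pairs when several solitons collide. It remains of the same order up to times of order $\varepsilon^{-3}$, the time scale of the solitons' own dynamics.

For shallow solitons, the stability observed numerically in [4] therefore holds for oblique as well as head-on collisions, but the collisions are not elastic. The theorem does not cover the deeper solitons simulated in [4], and it makes no statement about the limits $t\to\pm\infty$ at fixed $\varepsilon$.
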